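\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\dv}{\operatorname{div}}\newcommand{\curl}{\operatorname{curl}}
\newcommand{\inc}{\operatorname{inc}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}\newcommand{\tri}{\operatorname{tri}}
\newcommand{\av}[1]{\langle #1\rangle}\newcommand{\OO}{\mathcal O}
\newcommand{\ee}{\mathbf e}\newcommand{\bt}{\mathbf t}\newcommand{\bn}{\mathbf n}
\newcommand{\bb}{\mathbf b}\newcommand{\bu}{\mathbf u}
\newcommand{\cS}{\mathcal S}\newcommand{\cU}{\mathcal U}\newcommand{\cC}{\mathcal C}
\newcommand{\kk}{\mathsf k}\newcommand{\jj}{\mathsf j}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}\newtheorem{defn}[thm]{Definition}
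\numberwithin{equation}{section}

\title{On Compactly Supported Euler Flows with Critical H\"older Regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For every $0<\alpha\le 1/3$ we determine the kinetic energy profiles of the $C^\alpha$ Euler flows supported in a ball of $\R^3$. They are exactly the bounded nonnegative functions of class $C^{2\alpha/(1-\alpha)}$. We also find, up to a constant, the least H\"older norm needed to realize a given profile. In particular, every nonnegative Lipschitz function with compact support is the energy profile of a compactly supported flow in the Onsager critical class $C^{1/3}_{t,x}$. Our second result is that any smooth Euler flow can be changed inside any bounded open subset of space-time, by an amount that is small in $C^{1/3}_{t,x}$, so as to violate energy conservation. Both results come from an iteration that keeps the local energy balance exactly and gains a power over the Onsager scaling at each stage.
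\end{abstract}

\section{Introduction}

We study the incompressible Euler equations
\begin{equation}\tag{E}\label{E}
\partial_tv+\dv(v\otimes v)+\nabla p=0,\qquad \dv v=0
\end{equation}
on $\R\times\R^3$. A weak solution consists of a continuous $v$ and a locally bounded $p$ that solve \eqref{E} as distributions. Its energy profile is $e(t)=\int|v|^2(t,x)\,dx$.

Onsager \cite{Ons} predicted that $1/3$ is the threshold H\"older exponent for the conservation of $e$. Conservation above the threshold is proved in \cite{CET,CCFS}. For $\alpha\le1/3$, Isett \cite{I1} showed that the profile of a solution in $L^\infty_tC^\alpha_x$ is H\"older continuous with exponent
\[
\gamma=\frac{2\alpha}{1-\alpha},
\]
where $\gamma=1$ means Lipschitz. Isett and Oh \cite{IO} used the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS} to prove two theorems for $\alpha<1/5$. First, every nonnegative compactly supported function with H\"older exponent greater than $\gamma$ is the profile of a compactly supported $C^\alpha_{t,x}$ flow. Second, every smooth flow has localized perturbations, small in $C^\alpha_{t,x}$, that change its energy.

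The range $\alpha<1/3$ was reached on the torus by Isett \cite{I2}, and with smooth positive profiles by Buckmaster, De Lellis, Sz\'ekelyhidi and Vicol \cite{BDSV}. De Rosa and Tione \cite{DT} treated positive profiles with exponent greater than $\gamma$, also on the torus. Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP} obtained compact support in $\R^3$ for $\alpha<1/3$, with smooth positive profiles on a time interval. Isett \cite{I3} constructed nonconservative flows in $\bigcap_{\alpha<1/3}C^\alpha$ and left the case $\alpha=1/3$ open. See \cite{GR,GKN} for the planar and the locally dissipative problems below $1/3$, and \cite{CP} for borderline examples with an external force.

Our first theorem removes the loss in both exponents and includes the endpoint. Let $B$ be the open unit ball, and put
\[
\mathcal N(e)=\|e\|_{C^0}^{1/2}+[e]_{C^\gamma}^{(1-\alpha)/2}.
\]

\begin{thm}[Characterization of energy profiles]\label{T1}
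Let $0<\alpha\le1/3$. A function $e:\R\to[0,\infty)$ is the energy profile of a weak solution $v\in L_t^\infty C_x^\alpha$ supported in $\R\times B$ if and only if $\mathcal N(e)<\infty$. More precisely, there is $C=C(\alpha)$ with the following properties.
\begin{enumerate}
\item Every such solution satisfies $\|v\|_{L^\infty_tC^\alpha_x}\ge C^{-1}\mathcal N(e)$.
\item If $\mathcal N(e)<\infty$, there is a solution with profile $e$ such that $\supp(v,p)\subseteq\supp e\times B$ and
\[
\|v\|_{L^\infty_tC^\alpha_x}\le C\mathcal N(e),\qquad \|v\|_{C^\alpha_{t,x}}\le C\mathcal N(e)(1+\mathcal N(e)).
\]
\end{enumerate}
\end{thm}

\begin{thm}[Critical perturbations of smooth flows]\label{T2}
Let $(\bar v,\bar p)$ be a smooth solution of \eqref{E}. Let $\Omega\subset\R\times\R^3$ be bounded and open, let $K\subset\Omega$ be compact, and let $\varepsilon>0$. Then there is a weak solution $(v,p)$ that equals $(\bar v,\bar p)$ outside $\Omega$ and satisfies $\|v-\bar v\|_{C^{1/3}_{t,x}}<\varepsilon$, with
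\[
\int\big(|v|^2-|\bar v|^2\big)(t,x)\,dx>0\qquad\text{whenever }K\cap(\{t\}\times\R^3)\neq\emptyset .
\]
\end{thm}

By \cite{CET}, the exponent $1/3$ cannot be raised in either theorem. By scaling, the flows of Theorem \ref{T1} fit into any open set, and therefore also into a torus. A profile equal to $1-t$ on $[0,1]$ gives a $C^{1/3}_{t,x}$ flow that loses energy at a constant rate until it comes to rest. This settles the endpoint case of Onsager's conjecture as formulated in \cite{I3}. We do not treat dimension two, the sign of the local dissipation, or the Baire category part of the conjecture in \cite{IO}.

\subsection{New Ideas in the Construction}

The size of the stress $R$ times the size of $\nabla v$ has the dimension of an energy flux. At the exponent $1/3$ this product must stay bounded, so the iteration cannot afford to lose a constant at each stage. We arrange instead that the product decreases. This can happen only if the true flux $R:\nabla v$ is far smaller than the product, so we carry the local energy balance as an exact equation. Each stage makes three corrections.

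The main one, which comes second, is a single plane wave whose polarization and normal run through a cycle. The wave is never switched off, since that would send its energy to small scales. To change its normal, we rearrange its values in the plane perpendicular to the velocity. Its profile is chosen so that the stress it leaves behind does no work against it.

The first correction prepares for this wave. It absorbs the difference between the stress of the wave and the given stress. The cycle is staggered in space, which makes the pressure correction local and allows compact support.

The third correction cancels the stress left by the wave, using thin rolls aligned with its shear. We make the velocity of the wave constant along the streamlines of the rolls. The shear then produces no error at leading order, and this is the source of the gain.

Several ingredients come from earlier work. The relaxed energy balance is a variant of the one introduced by Isett \cite{I4} and used in \cite{DK}. Fast time oscillations with a linear corrector appear in \cite{CL,GR}. We use unidirectional flows as in \cite{DaS}, a passively transported velocity component as in \cite{DM}, the rotation of a square as in \cite{Dep}, and planar stationary flows built from eigenfunctions as in \cite{CDS}. Double curl potentials, the solution operator for the symmetric divergence equation, and the treatment of vanishing profiles by positive parts are taken from \cite{IO}.

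\section{Organization of the Paper}

Section \ref{sML} states the Main Lemma. Section \ref{sPre} sets up the calculus of oscillating functions and shows how to turn approximate corrections into exact ones. Sections \ref{s1}--\ref{s3} construct the three corrections and prove the Main Lemma. Theorem \ref{T1} is proved in Section \ref{sEn}, and Theorem \ref{T2} in Section \ref{sPert}.

\section{The Main Lemma}\label{sML}

Write $D_v=\partial_t+v\cdot\nabla$ and $\dv(a\otimes b)=\partial_j(a^jb)$.

\begin{defn}
A \emph{relaxed flow with source $\sigma$} is a smooth tuple $(v,p,R,\kappa,\varphi)$, with $R$ a symmetric tensor, $\kappa$ a scalar and $\varphi$ a vector, such that
\begin{equation}\label{RF}
D_vv+\nabla p+\dv R=0,\qquad \dv v=0,\qquad D_v\kappa+R:\nabla v+\dv\varphi=\sigma .
\end{equation}
\end{defn}

No signs are imposed. The equations imply
\begin{equation}\label{bal}
\partial_t\big(\tfrac12|v|^2+\kappa\big)+\dv\big((\tfrac12|v|^2+\kappa+p)v+Rv+\varphi\big)=\sigma .
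\end{equation}
We measure functions in frames that follow the trajectories $X$ of $v$:
\[
\|f\|_{v,\ell,\tau}=\sup_{X,\,t,\,|x|\le\ell}\ \sup_{a,\beta}\ \frac{\tau^a\ell^{|\beta|}}{((a+|\beta|)!)^2}\,\Big|\partial_t^a\partial_x^\beta\big[f(t,X(t)+x)\big]\Big| .
\]

\begin{defn}
A relaxed flow has \emph{levels below $(\ell,U)$} if, with $\tau=\ell/U$ and $\|\cdot\|=\|\cdot\|_{v,\ell,\tau}$,
\[
\|\nabla v\|\le\tau^{-1},\qquad \|R\|,\ \|\kappa\|\le U^2,\qquad\|\varphi\|\le U^3 .
\]
\end{defn}

This property persists when $\ell$ is decreased.

\begin{lem}[The Main Lemma]\label{ML}
There are constants $\delta\in(0,1/4)$, $\eta>0$ and $A_0,C_0\ge1$ with the following property. Let a relaxed flow with source $\sigma$ have levels below $(\ell,U)$. Let $b$ be a function such that
\begin{gather}
0\le b\le2A_0U^2,\qquad b\ge A_0U^2\ \text{ wherever }\ |R|+|\kappa|+U^{-1}|\varphi|>\eta U^2,\label{b1}\\
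\ell\|\nabla b\|+\tau\|D_vb\|+\tau\sup|\sigma|\le\eta U^2 .\label{b2}
\end{gather}
Then there is a relaxed flow $(v',p',R',\kappa',\varphi')$ with source $\sigma+D_vb$ and levels below $(\delta^3\ell,\delta U)$. It equals the given flow outside $\supp b$, and
\begin{equation}\label{inc}
|v'-v|\le C_0U,\qquad |p'-p|+\ell|\nabla(p'-p)|\le C_0U^2 .
\end{equation}
\end{lem}

The proof is local, and gives the following version as well. Say that a bound holds \emph{on $E$} if it holds with the supremum restricted to $(t,X(t))\in E$. Let $E\supseteq\supp b$, and suppose that the hypotheses hold on
\[
E^+=\{(t',X(t')+x):(t,X(t))\in E,\ |t'-t|\le\tau,\ |x|\le10\ell\}.
\]
Then the new levels hold on $E$.

\section{Preliminaries on Oscillating Corrections}\label{sPre}

\subsection{Parameters}

By scaling, take $\ell=U=1$. We choose large integers $N$, $M$, $P$ in this order, and then a small $\eta$. Put $\epsilon=1/P$, $G=P^N$ and
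\begin{equation}\label{par}
\begin{gathered}
\lambda=G^{200},\qquad h=G^{-104},\qquad \mu=G^{105},\qquad T=G^{20},\\
\Lambda=P^5/\lambda,\qquad A_0=P^2,\qquad \delta=G^{-103}.
\end{gathered}
\end{equation}
Constants never depend on $P$ or on the given flow. We write $f\preceq a$, or $f=\OO(a)$, if $|f|\le C'P^Ca$, where $C$ is absolute and $C'$ may depend on $N,M$. The symbol $O$ allows no power of $P$. At the end, $N$ is fixed so large that the factors $P^C$ are below $G^{1/2}$.

Expansions are carried to a finite order that grows with $M$. A quantity is \emph{negligible}, written $f\approx0$, if it is bounded by $G^{-M'}$ with $M'\to\infty$ as $M\to\infty$. Only a fixed accuracy is needed in the end.

Define $\chi>0$ by
\begin{equation}\label{chi}
b+G^{-M}=\tfrac16P^2\chi^2+\tfrac32\Lambda\chi .
\end{equation}
Then $\chi\le4$, and $\chi\ge1$ where $b\ge A_0/2$. Since $\eta$ is chosen last, $\sigma$, $D_vb$, $\nabla\log\chi$ and $D_v\log\chi$ are negligible.

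\subsection{Gevrey bounds}

``Gevrey'' means of order $2$, and all cutoffs and mollifiers are Gevrey. Bounded families of Gevrey functions are stable under products, derivatives, composition, nondegenerate inversion and the solution of ordinary differential equations, if the scale is reduced by a constant factor; see \cite{Kom}. For this reason the finite loss of derivatives in a stage causes no difficulty.

Call $f$ \emph{regular at scale $(\ell,\tau)$ along $v$} if $\|f\|_{v,\ell',\tau'}$ is bounded by a power of $G$ for some $\ell',\tau'$ with $\ell\preceq\ell'$ and $\tau\preceq\tau'$. We use two facts repeatedly.

\smallskip
\noindent\textbf{(G1)} If $f$ is regular and $|f|\le a$, where $a$ is a power of $G$, then its norm is $\preceq a$ after the scale is reduced by a constant. Indeed, in rescaled variables the Landau--Kolmogorov inequality gives
$\|\nabla^kf\|_0\le C_j^k\|f\|_0^{1-1/j}\|f\|_{C^{jk}}^{1/j}$, and $((jk)!)^{2/j}\le C_j^k(k!)^2$. Take $j$ large.

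\smallskip
\noindent\textbf{(G2)} Let $\mathbf z(t,x)$ be a finite list of functions such that $\ell\nabla\mathbf z$ and $\tau D_{v'}\mathbf z$ are bounded Gevrey functions of $\mathbf z$. Then every bounded Gevrey function of $\mathbf z$ has bounded norm $\|\cdot\|_{v',c\ell,c\tau}$. Indeed, $\mathbf z(t,X(t)+x)$ is found by solving two Gevrey differential equations, one along $X$ and one along a segment.

\smallskip
By (G1), only supremum norms have to be estimated, and derivatives of negligible functions are negligible.

\subsection{Profiles}

A \emph{profile} is a function of $(t,x)$ and of finitely many angles. It is periodic and Gevrey in the angles and regular in $(t,x)$. We evaluate it by substituting given phase functions for the angles. A phase need only be defined near the set where the profile depends on its angle. The operators $\nabla$ and $D_v$ act on profiles by the chain rule, and a subscript $x$ means that the angles are frozen. We write $\av f$ for the mean over the angles, which commutes with $\nabla$ and $D_v$, and $f^\circ=f-\av f$.

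The three corrections take $v$ to $v_1$, then to $v_2$, then to $v_3$. Their scales are as follows.
\[
\begin{array}{c|c|c|c}
\text{correction}&\text{scale in }(x,t)&\text{scale in the angles}&\text{scale of the result}\\\hline
1&(1,1)&1&(P^{-1},P^{-3})\\
2&(h,h)&h&(G^{-304},G^{-200})\\
3&(G^{-304},G^{-200})&1&(G^{-305},G^{-205})
\end{array}
\]
The second column refers to the old flow, and the last to the new one. The last column will follow from (G2), where $\mathbf z$ consists of the rescaled phases and the rescaled coordinates of a frame of the old flow.

In each case we shall see that $\Delta$ is a small perturbation of its part that acts on the angles, and that this part is inverted by Fourier series. A truncated Neumann series then defines an operator $\Delta^{-1}$ on profiles with zero mean in the spatial angles. It is local in $(t,x)$. It is a two-sided inverse up to negligible terms, and hence commutes with $\nabla$ up to such terms.

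\subsection{From approximate to exact corrections}

Given a relaxed flow and a second tuple $(v+u,p+q,R',\kappa',\varphi')$, put
\begin{equation}\label{Zkj}
\begin{gathered}
Z=u\otimes u+qI+R'-R,\qquad \kk=\tfrac12|u|^2+\kappa'-\kappa,\\
\jj=(\tfrac12|u|^2+q+\kappa')u+(R'-R)u+\varphi'-\varphi .
\end{gathered}
\end{equation}
The second tuple is a relaxed flow with the same source if and only if
\begin{equation}\label{L}
\dv u=0,\qquad D_vu+u\cdot\nabla v+\dv Z=0,\qquad D_v\kk+\dv\jj+Z:\nabla v+R:\nabla u=0 .
\end{equation}
To see this, subtract the two energy equations and add $u$ times the second equation of \eqref{L}. The system \eqref{L} is \emph{linear} in $(u,Z,\kk,\jj)$.

In the first correction the angles are a spatial pair $y$ and a fast time $\vartheta=P^3t$. In that case ``mean zero'' in the next lemma means that $u,Z$ have zero mean in $y$ and that all four profiles have zero mean in $\vartheta$.

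\begin{lem}\label{exact}
Let $(u,Z,\kk,\jj)$ be mean zero profiles that solve \eqref{L} up to negligible errors. Then they differ by negligible terms from an exact solution, whose support in $(t,x)$ is no larger.
\end{lem}

\begin{proof}
With $a=-\Delta^{-1}u$ we have $u\approx\curl\curl a$, and we replace $u$ by this field. For a test field $\phi$ with symmetric gradient $\varepsilon$,
\[
\iint(D_vu+u\cdot\nabla v)\cdot\phi=-\iint a\cdot\curl\curl(\partial_t\phi+2\varepsilon v).
\]
Since $\curl\curl\phi=2(\nabla\tr\varepsilon-\dv\varepsilon)$, the field paired with $a$ equals $2D_v(\nabla\tr\varepsilon-\dv\varepsilon)$ plus contractions of $\nabla v\otimes\nabla\varepsilon$ and $\nabla^2v\otimes\varepsilon$. Moving the derivatives from $\varepsilon$ to $a$ gives a symmetric $Z^0$ with
\[
D_vu+u\cdot\nabla v+\dv Z^0=0 .
\]
It is a linear differential expression in $a$, built from $D_v$, $\nabla$ and derivatives of $v$, so it has mean zero.

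For a symmetric tensor $\Gamma$, let $\inc\Gamma=\curl(\curl\Gamma)^t$. This tensor is symmetric and divergence free. On the Fourier side one checks that $\Delta^2\Gamma-\inc\inc\Gamma$ is a differential expression in $\dv\Gamma$. Since $\dv(Z-Z^0)\approx0$, we may replace $Z$ by $Z^0+\inc\Gamma$ with $\Gamma=\inc\Delta^{-2}(Z-Z^0)$. The first two equations now hold exactly.

If $a$ and $\Gamma$ are arbitrary test functions, then \eqref{RF} gives
\[
\iint Z:\nabla v+R:\nabla u=\iint v\cdot(D_vu+u\cdot\nabla v)+u\cdot D_vv=0 .
\]
Hence, on integrating by parts, the term without derivatives of $(a,\Gamma)$ drops out, and
\[
Z:\nabla v+R:\nabla u=D_v\kk^0+\dv\jj^0
\]
with $\kk^0,\jj^0$ linear differential expressions in $(a,\Gamma)$. For our profiles, $\kk^1=\kk+\kk^0$ and $\jj^1=\jj+\jj^0$ have mean zero and satisfy $D_v\kk^1+\dv\jj^1\approx0$. It remains to make this relation exact.

Let $\mathcal LX=D_vX-X\cdot\nabla v$, so that $\dv\mathcal LX=D_v\dv X$. In the second and third corrections, put $X=\nabla\Delta^{-1}\kk^1$ and replace $(\kk^1,\jj^1)$ by
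\[
\big(\dv X,\ -\mathcal LX-\curl\curl\Delta^{-1}(\jj^1+\mathcal LX)\big).
\]
In the first correction, $\mathcal L$ and $D_v$ equal $P^3\partial_\vartheta+O(1)$, so Neumann series invert them on profiles with zero mean in $\vartheta$. Solve $\mathcal LX\approx-\jj^1$. Then $D_v(\kk^1-\dv X)\approx0$, so $\kk^1\approx\dv X$, and we use $(\dv X,-\mathcal LX)$.
\end{proof}

In our applications the four profiles are negligible where $b\le2G^{-M}$, because $\chi$ is negligible there. Before applying the lemma we multiply them by a cutoff function of $G^Mb$ that vanishes for $b\le G^{-M}$. Thus no correction changes the flow outside $\supp b$.

For the second and third corrections we use the lemma in the following form.

\begin{cor}\label{step}
Let $u,q,S,\kappa^\circ$ be mean zero profiles, with $S$ symmetric, such that
\[
\dv u\approx0,\qquad (D_vu+u\cdot\nabla v+u\cdot\nabla u)^\circ+\nabla q+\dv S\approx0 .
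\]
Then there is a relaxed flow with the same source such that $v'\approx v+u$, $p'\approx p+q$ and
\begin{gather*}
R'\approx R-\av{u\otimes u}+S,\qquad \kappa'\approx\kappa-\tfrac12\av{|u|^2}+\kappa^\circ,\\
\varphi'\approx\varphi-\big\langle(\tfrac12|u|^2+q+\kappa^\circ)u+Su\big\rangle-\nabla\Delta^{-1}(D_{v'}\kappa'+R':\nabla v')^\circ .
\end{gather*}
\end{cor}

\begin{proof}
With these formulas, $Z,\kk,\jj$ have mean zero. The coefficients of \eqref{L} do not depend on the angles, so the means of its equations vanish. The oscillating parts are negligible by the hypotheses and the choice of $\varphi'$. Apply Lemma \ref{exact}.
\end{proof}

\section{The First Correction: Preparing the Stress}\label{s1}

\subsection{The profile of the wave}

Let $w(z;t,x)$ be a vector valued polynomial in $z\in[-1,1]$ whose mean $\av w_z$ is zero. Given a velocity field $v_1$, define
\begin{equation}\label{F}
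\begin{gathered}
Q=\av{w\otimes w}_z,\qquad J=\tfrac12\av{|w|^2w}_z,\qquad c=-\int_{-1}^z\dv w,\\
F=D_{v_1}w+w\cdot\nabla v_1+w\cdot\nabla w+c\,\partial_zw-\dv Q,\qquad \Sigma=\int_{-1}^zF .
\end{gathered}
\end{equation}
Here $F$ is the force needed to maintain a wave with profile $w$, and $\Sigma\cdot\partial_zw$ is the work of the corresponding stress. Integration by parts in $z$ gives $\av F_z=0$ and
\begin{equation}\label{work}
\av{\Sigma\cdot\partial_zw}_z=-\big(\tfrac12D_{v_1}\tr Q+Q:\nabla v_1+\dv J\big).
\end{equation}

Let $E_0,\dots,E_5$ be $e_1,e_2,e_3,e_1,-e_2,e_3$, and let $E_{n+6}=-E_n$. Choose a Gevrey function $\phi$ on $[0,1]$ that equals $0$ on $[0,1/8]$ and $\pi/2$ on $[7/8,1]$. We require that it equal $\pi/4$ on one interval and be linear with nonzero slope on another. For $n\le s\le n+1$ put $\phi=\phi(s-n)$, $\Omega=\partial_s\phi$ and
\[
\ee(s)=\cos\phi\,E_n+\sin\phi\,E_{n+1},\qquad \ee^\perp(s)=-\sin\phi\,E_n+\cos\phi\,E_{n+1}.
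\]
Each coordinate plane occurs twice with each relative sign of $E_n,E_{n+1}$. Hence
\begin{equation}\label{iso}
\frac1{12}\sum_{j=0}^{11}(\ee\otimes\ee)(s+j)=\frac13I .
\end{equation}

\begin{prop}\label{P1}
There are a relaxed flow $(v_1,p_1,R_1,\kappa_1,\varphi_1)$ with source $\sigma+D_vb$, functions $s(t,x)$ and $\xi_n(t,x)$, and a polynomial $w$ of degree independent of $P$, such that:
\begin{enumerate}
\item On $\{|s-n|\le3\}$ we have $D_{v_1}\xi_n=0$ and $k_n:=\nabla\xi_n=E_n\times E_{n+1}+O(\epsilon)$.
\item $\av w_z=0$ and $w=P\chi\,(z\,\ee(s)+O(\epsilon))$. Moreover $w\perp k_n$ for $n\le s\le n+1$, and $w\parallel k_{n-1}\times k_n$ for $|s-n|\le1/10$.
\item $R_1\approx Q+\Lambda\chi I$, \ $\kappa_1\approx\frac12\tr Q+\frac32\Lambda\chi$, \ $\varphi_1\approx J$.
\item $F=O(P^4\chi)$ and $\Sigma\cdot\partial_zw\approx0$.
\end{enumerate}
The functions $\nabla v_1$, $R_1$, $\kappa_1$, $\varphi_1$, $\nabla s$, $D_{v_1}s$, $k_n$ and $w/\chi$ are $\OO(1)$ and regular at scale $(P^{-1},P^{-3})$ along $v_1$.
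\end{prop}

The rest of this section proves the proposition.

\subsection{The clock}

Let $g_0$ be a Gevrey function on $[0,1]$ that equals $0$ near $0$ and $1$ near $1$, and is linear on an interval over which it rises by $24$. Put $g(j+y)=j+g_0(y)$ for $j=0,\dots,11$, and extend $g$ evenly with period $24$. The distribution of $g$ modulo $12$ is invariant under translation by $1$.

Fix a small constant $t_*$. For $j\in\Z$ solve $D_v\zeta_j=0$, with $\zeta_j$ equal at time $jt_*$ to $x_1$ if $j$ is odd and to $x_2$ if $j$ is even. On $|t-jt_*|<t_*$ its gradient stays close to the initial value. There the phase of the angle $y_1$, respectively $y_2$, is $P\zeta_j$. We have $\nabla=P\nabla_y+\nabla_x$, where $\nabla_y=\sum\nabla\zeta_j\,\partial_{y_j}$ is elliptic on the torus of $y$. So each term of the series for $\Delta^{-1}$ gains a factor $\epsilon$.

Let $\vartheta=P^3t$, with period $12$. Take a cutoff $\iota$ supported in $(-1,1)$ and equal to $1$ on $[-2/3,2/3]$, and set
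\[
s=\vartheta+H(t,y),\qquad H=\sum_j\iota(t/t_*-j)\,g(P\zeta_j).
\]
At each time one of the cutoffs equals $1$. Averaging first in the corresponding angle and using \eqref{iso}, we get
\begin{equation}\label{marg}
\av{\ee\otimes\ee}_y=\av{\ee\otimes\ee}_\vartheta=\tfrac13I .
\end{equation}
There is also a Gevrey weight $\nu(t,y)$ such that
\begin{equation}\label{nu}
\av{\nu f(s)}_y=\av f_s:=\frac1{12}\int_0^{12}f\qquad\text{for every $12$-periodic }f .
\end{equation}
For a single angle, take a weight on the linear part of $g_0$ whose image modulo $12$ is Lebesgue measure. Then combine these weights by a partition of unity in $t$ subordinate to the sets where the cutoffs equal $1$.

\subsection{The equations}

We correct the relaxed flow $(v,p,R,\kappa+b,\varphi)$, whose source is $\sigma+D_vb$. At the cost of negligible errors, replace $b$ by $b+G^{-M}$, and multiply $R,\kappa,\varphi$ by a cutoff function of $b/A_0$ so that they are supported in $\{\chi\ge1\}$. This is allowed by \eqref{b1}. We look for
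\begin{gather*}
u=\chi^2\bar u,\qquad q=P^2\chi^2\bar q-\Lambda\chi,\qquad w=P\chi\bar w,\\
\bar w=(z+A)(\cos\phi\,E_n^*+\sin\phi\,E_{n+1}^*)+B(-\sin\phi\,E_n^*+\cos\phi\,E^*_{n+1}).
\end{gather*}
Here $E_n^*=\pm k_{n-1}\times k_n$, with the sign that makes it close to $E_n$. The unknowns $\bar u,\bar q,A,B$ are formal power series in $\epsilon$, whose coefficients are profiles with Gevrey bounds independent of $P$. We require $\av{\bar u}_y=\av{\bar u}_\vartheta=0$. At each order,
\[
A=\sum_{k\ge1}A_kL_k(z),\qquad B=\sum_{k\ge1}B_kL_k(z)
\]
are finite sums of Legendre polynomials, and $B=0$ for $|s-n|\le1/10$. With $v_1=v+u$, the series $k_n$ solves $D_{v_1}k_n+(\nabla v_1)^tk_n=0$ and equals $E_n\times E_{n+1}$ at $\vartheta=n$. This equation reads $\partial_\vartheta k_n=O(\epsilon^2)$, and $s-\vartheta$ is bounded. So $k_n$ is determined by coefficients of $\bar u$ of lower order.

Define $R_1,\kappa_1,\varphi_1$ by the right sides in item 3, and $Z,\kk,\jj$ by \eqref{Zkj}. We impose:
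\begin{itemize}
\item[(a)] $\av\kk_\vartheta=0$, and the part of the third equation of \eqref{L} with zero mean in $\vartheta$;
\item[(b)] $\Sigma\cdot\partial_zw$ is a multiple of $1-z^2$ by a factor independent of $z$;
\item[(c)] $\av\jj_\vartheta=0$;
\item[(d)] $\av Z_y=\av Z_\vartheta=0$;
\item[(e)] $\dv u=0$, and the part of the second equation of \eqref{L} with zero mean both in $y$ and in $\vartheta$.
\end{itemize}
After division by the factor shown below, each quantity is a power series in $\epsilon$ with bounded coefficients. Bars denote quantities formed from $\bar w$.
\[
\begin{array}{c|c|c}
\text{quantity}&\text{factor}&\text{value at }\epsilon=0\\\hline
\kk&P^2\chi^2&\frac12\tr\bar Q-\frac16\\
\text{third equation}&P^5\chi^2&\frac12\partial_\vartheta\tr\bar Q\\
\Sigma\cdot\partial_zw&P^5\chi^2&\big(\int_{-1}^z\partial_\vartheta\bar w\big)\cdot\partial_z\bar w\\
\jj&P^3\chi^3&\bar J\\
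Z&P^2\chi^2&\bar Q+\bar qI\\
\dv u&P\chi^2&\dv_y\bar u\\
\text{second equation}&P^3\chi^2&\partial_\vartheta\bar u+\dv_y(\bar Q+\bar qI)
\end{array}
\]

\subsection{Solving the equations}

At order zero take $A=B=0$. Then $\bar Q=\frac13\ee\otimes\ee$ and $\bar J=0$, so (a)--(c) hold. By \eqref{marg}, condition (d) holds if both partial means of $\bar q$ equal $-1/9$. The Helmholtz decomposition in $y$ and an integration in $\vartheta$ determine $\bar u$ and the rest of $\bar q$ from (e).

To solve at every higher order, it suffices to give a right inverse of the linearization at this solution. The variations of $\bar Q$ and $\bar J$ are
\[
\tfrac23A_1\,\ee\otimes\ee+\tfrac13B_1\mathbf N\qquad\text{and}\qquad\tfrac1{15}(3A_2\ee+B_2\ee^\perp),
\]
where $\mathbf N=\ee\otimes\ee^\perp+\ee^\perp\otimes\ee$. Put $\beta_k=\int_{-1}^zL_k$. The $\beta_k$ with $k\ge1$ form a basis of the polynomials that vanish at $\pm1$, and $(z^2-1)L_k'=k(k+1)\beta_k$. So the variation of the work is
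\begin{equation}\label{Leg}
\int_{-1}^z(\partial_\vartheta A-\Omega B)+\tfrac12(z^2-1)\,\Omega\,\partial_zB
=\sum_{k\ge1}\Big(\partial_\vartheta A_k+\big(\tfrac12k(k+1)-1\big)\Omega B_k\Big)\beta_k .
\end{equation}
We now meet the conditions in turn. No step disturbs the earlier ones.

\smallskip
(a) This prescribes $\av{A_1}_\vartheta$ and $\partial_\vartheta A_1$, and determines $A_1$.

(b) This prescribes the coefficients in \eqref{Leg} for $k\ge2$. Let $B_k$ be a fixed bump in $s$, supported where $\Omega\ne0$, times a factor independent of $\vartheta$. Choose the factor to match the mean in $\vartheta$, and integrate to find $A_k$.

(c) Let $a(s)$ be supported where $\Omega$ is a nonzero constant. The pair $A_2=a$, $B_2=-a'/(2\Omega)$ does not affect \eqref{Leg}. An integration by parts shows that it changes $\av{\bar J}_\vartheta$ by $\frac16\av{a\ee}_s$. These vectors span $\R^3$.

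(d) The two partial means of $\bar q$ take care of the trace. It remains to arrange $\av{B_1\mathbf N}_\vartheta=\Phi_1(y)$ and $\av{B_1\mathbf N}_y=\Phi_2(\vartheta)$, for given traceless tensors with equal means. On the intervals where $\phi=0$ or $\phi=\pi/4$, the tensor $\mathbf N$ is constant, and its values there span the traceless symmetric tensors. Choose a basis $\mathbf N_i$ of such values, and admissible nonnegative bumps $a_i(s)$ of mean one in the corresponding intervals. If $\Phi_1=\sum\Phi_{1,i}\mathbf N_i$, then $B_1=\sum a_i(s)\Phi_{1,i}(y)$ reduces us to the case $\Phi_1=0$. In that case write
\[
\Phi_2=\sum_i\sum_{k\ne0}f_{ik}\,\mathrm e_k(\vartheta)\,\mathbf N_i,\qquad \mathrm e_k(\vartheta)=\exp(2\pi\sqrt{-1}\,k\vartheta/12),\qquad c_{ik}=\av{a_i\mathrm e_k}_s .
\]
Note that $\sup_{k\neq0}|c_{ik}|<1$. Take
\[
B_1=\nu\sum_i\sum_{k\neq0}f_{ik}\,\mathrm e_k(\vartheta)\,a_i(s)\,\frac{1-c_{ik}\mathrm e_{-k}(s)}{1-|c_{ik}|^2}.
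\]
By \eqref{nu}, $\av{B_1\mathbf N}_y=\Phi_2$. Since $\mathrm e_k(\vartheta)=\mathrm e_k(s)\mathrm e_{-k}(H)$, we have $\av{B_1\mathbf N}_\vartheta=0$.

(e) Use the Helmholtz decomposition, as at order zero.

\smallskip
All these operations act at a fixed $(t,x)$ and preserve Gevrey bounds. None of them introduces an angle $y_i$ at a time when its cutoff is not in use.

Truncate the series at a high order. The partial means of \eqref{L} omitted from (a) and (e) are negligible, because the corresponding means of $u,Z,\kk,\jj$ are. We subtract those negligible means and apply Lemma \ref{exact}. This gives the relaxed flow and item 3. The regularity follows from (G2).

Solve $D_{v_1}\xi_n=0$ with $\xi_n=(E_n\times E_{n+1})\cdot x$ at $t=n\epsilon^3$. By Gronwall's inequality, $\nabla\xi_n$ differs negligibly from the truncated series $k_n$. From now on we use $\nabla\xi_n$ in the formula for $\bar w$. This gives items 1 and 2. Finally, the source and the derivatives of $\chi$ are negligible. So item 3 and the energy equation in \eqref{RF} show that \eqref{work} is negligible. Together with (b), this gives item 4. \qed

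\section{The Second Correction: The Plane Wave}\label{s2}

The angles are now $\theta_n=\lambda\xi_n$, with period $4$. Profiles depend on $\theta_{n-1},\theta_n$ where $|s-n|<1/10$, and on $\theta_n$ alone on the rest of $\{n\le s\le n+1\}$. Put $\nabla_\theta=\sum k_n\partial_{\theta_n}$, so that $\nabla=\lambda\nabla_\theta+\nabla_x$. By Proposition \ref{P1},
\begin{equation}\label{perp}
w\cdot\nabla_\theta=0 .
\end{equation}
``Even'' and ``odd'' refer to $\theta\mapsto-\theta$. Put $\bt=\partial_zw/|\partial_zw|$.

\subsection{Changing the normal}

\begin{lem}\label{sq}
There are uniformly bi-Lipschitz, area preserving maps $\Psi_r$ of $[-1,1]^2$, $0\le r\le1$, with $\Psi_0=\mathrm{id}$ and $\Psi_1(X,Y)=(Y,-X)$. For $|\beta|\ge1$ they satisfy
\[
|\partial^\beta_{r,X,Y}\Psi|\le C^{|\beta|}(|\beta|!)^2d^{1-|\beta|},
\]
where $d$ is the distance to the boundary.
\end{lem}

\begin{proof}
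Smooth the function $\min(a,b)$ inside the cone $1/2<a/b<2$, keeping it symmetric, nondecreasing and homogeneous of degree one. Near the boundary of the square, let $\mathcal H$ be this function of $(1-|X|,1-|Y|)$. Extend $\mathcal H$ inward so that it is invariant under quarter turns, has negative radial derivative, and equals $1-X^2-Y^2$ near the origin.

For a point of the square, let $\mathcal I$ be the area outside its level curve. Let $\varpi\in\R/\Z$ be its Hamiltonian travel time from the positive $X$ axis, divided by the period. The action-angle map $(\mathcal I,\varpi)$ has Jacobian $\pm1$. Near the boundary, the travel time is affine along the sides and homogeneous of degree one in each corner cone, and the period is affine in $\mathcal H$. So this map satisfies the stated bounds there. Its inverse does too, since $\mathcal I$ is comparable to $d$. Let $\Psi_r$ shift $\varpi$ clockwise by $r/4$. Near the origin this is a rigid rotation, and $\Psi_1$ is the quarter turn by symmetry.
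\end{proof}

Let $\tri\theta=|\theta|-1$ on $[-2,2]$, extended with period $4$. Let $r(s)$ increase from $0$ to $1$ within $|s-n|\le1/40$. For $|s-n|\le1/2$ define
\[
\Theta(\theta,s)=\text{first component of }\Psi_{r(s)}(\tri\theta_{n-1},\tri\theta_n).
\]
These definitions agree for different $n$. For each $s$, the even Lipschitz function $\Theta$ is uniformly distributed on $[-1,1]$.

On the square take the fields $-(D\Psi)^{-1}\partial_s\Psi$ and $(D\Psi)^{-1}(1,0)$, and extend them to the torus by reflection. We obtain bounded odd fields $\mathbf r,\mathbf m$ such that, as distributions,
\begin{equation}\label{rm}
\partial_sf(\Theta)+\dv_\theta(f(\Theta)\mathbf r)=0,\qquad
\dv_\theta(f(\Theta)\mathbf m)=f'(\Theta)\quad\text{if }f(\pm1)=0 .
\end{equation}
Both identities follow by the change of variables $\Psi$ in each square. Since $\mathbf m\cdot\nabla_\theta\Theta=1$, the gradient $|\nabla_\theta\Theta|$ is bounded below. We regard $\mathbf r,\mathbf m$ as vectors in $\R^3$ by identifying $\partial_{\theta_n}$ with the vector dual to $k_n$ in the basis $k_{n-1},k_n,k_{n+1}$.

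From now on, $d$ is the distance in the variables $(\theta,s)$ to the set
\[
\mathcal Z=\bigcup_n\big\{\theta_n\in2\Z,\ n-\tfrac1{40}\le s\le n+1+\tfrac1{40}\big\},
\]
and $\omega=\min(1,h/d)$. Polynomials in $z$ are evaluated at $z=\Theta$.

\subsection{A stress that does no work}

\begin{lem}\label{str}
There are an odd symmetric tensor $\cS$ and an odd scalar $\pi$ such that
\[
\dv_\theta\cS+\nabla_\theta\pi\approx F(\Theta),\qquad \cS\bt\approx0,\qquad \cS=0\text{ on }\mathcal Z .
\]
Each is a finite sum of fixed $C^{1/2}$ functions of $(\theta,s)$ with regular coefficients of size $O(P^4\chi)$. Where $|s-n|\ge1/20$ for all $n$, these functions are Lipschitz.
\end{lem}

\begin{proof}
Where $\Theta=\tri\theta_n$, put $k^*=k_n/|k_n|^2$ and $V=\Sigma(\Theta)\tri'\theta_n$, and take
\[
\cS=k^*\otimes V+V\otimes k^*-(k_n\cdot V)\,k^*\otimes k^*,\qquad\pi=0 .
\]
Since $\Sigma(\pm1)=0$, this tensor is Lipschitz and vanishes at the kinks. Also $\cS\bt=k^*(V\cdot\bt)\approx0$. Here we used item 4 of Proposition \ref{P1}, and the bound $\Sigma=\OO(\chi)$ where $\chi$ is negligible.

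Now let $|s-n|\le1/10$, and rename the indices $n-1,n$ as $1,2$. Here $\bt$ is independent of $z$, so $F\cdot\bt\approx0$. In the plane spanned by $k_1,k_2$ we must solve
\[
\partial_i\cS^{ij}=F\cdot k_j-(k_i\cdot k_j)\,\partial_i\pi .
\]
We do so separately on the four squares $\{0\le\varsigma_i\theta_i\le2\}$, $\varsigma_i=\pm1$. On each square $F(\Theta)$ has integral zero. By reflection symmetry, its torque has the form $\varsigma_1M_1+\varsigma_2M_2$. Take
\[
\pi=a_1\cos(\tfrac{\pi}{2}\theta_1)\sin(\pi\theta_2)+a_2\sin(\pi\theta_1)\cos(\tfrac\pi2\theta_2).
\]
Its gradient has integral zero on each square. Its only nonzero first moments are $\int\theta_2\partial_1\pi$ and $\int\theta_1\partial_2\pi$, which are fixed nonzero multiples of $\varsigma_1a_1$ and $\varsigma_2a_2$. So $a_1,a_2$ can be chosen to cancel all four torques.

We apply on each square the linear operator of \cite{IO} for the symmetric divergence equation. For data with zero integral and zero torque, it gives a symmetric solution supported in the convex hull of the supports of the data and of a fixed smooth weight. We place the weight inside the square. In the defining formula, take the argument of the data as the integration variable $\theta'$. The resulting kernel is $O(|\theta-\theta'|^{-1})$, and its gradient is $O(|\theta-\theta'|^{-2})$. So the operator maps $L^\infty$ to $C^{1/2}(\R^2)$, and the solution vanishes on the sides. It is Lipschitz in $s$ because the data are. Take its odd part.

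Finally, join the two constructions by a partition of unity in $s$ on $1/30<|s-n|<1/20$.
\end{proof}

\subsection{Smoothing}

Let $[f]$ denote mollification at scale $h$ in $(\theta,s)$, with the coefficients that depend on $(t,x)$ frozen. The kernel is a product of even kernels with vanishing second moments. Put
\[
W=[w],\qquad\cU=(D_{v_1}s+w\cdot\nabla s)\,\mathbf r+c\,\mathbf m .
\]
For every polynomial $f(z;t,x)$, \eqref{rm} gives the exact identity
\begin{equation}\label{cons}
D_{v_1}[f]+\dv_x[fw]+\dv_\theta[f\cU]=[D_{v_1}f+w\cdot\nabla f+c\,\partial_zf].
\end{equation}
On the right, derivatives are taken at fixed $z$. To check it, note that the terms with $\partial_s$ cancel those with $\mathbf r$, and that $\partial_zc=-\dv w$.

Suppose that $f$ is Lipschitz, and that $g$ is bounded with $|\nabla_{\theta,s}g|\le C/d$. Then
\begin{equation}\label{com}
[fg]-[f][g]=O(h\omega),\qquad\nabla_{\theta,s}[g]=O(\omega/h).
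\end{equation}
Also $\av\omega\preceq h$ and $\|\omega\|_{L^3_\theta}\le Ch^{1/3}$.

Expand $[w^{\otimes j}]-W^{\otimes j}$, for $j=2,3$, in increments of $w$. Where $d>Ch$, the part that is quadratic in the first order Taylor terms vanishes by the moment condition. So this difference is $\OO(h^2\omega)$, and
\begin{equation}\label{mom}
\av{W\otimes W}=Q+\OO(G^{-312}),\qquad\tfrac12\av{|W|^2W}=J+\OO(G^{-312}).
\end{equation}

Each term of the series for $\Delta^{-1}$ gains $\OO(1/(\lambda h))=\OO(G^{-96})$. On a two dimensional torus, $\nabla_\theta\Delta_\theta^{-1}$ maps $L^3$ to $L^\infty$. Call a profile $f$ \emph{harmless} if $f\preceq G^{-96}\omega+G^{-112}$. For such $f$,
\begin{equation}\label{harm}
\nabla\Delta^{-1}f^\circ\preceq\lambda^{-1}\big(\sup\|f\|_{L^3_\theta}+G^{-96}\sup|f|\big)\preceq G^{-312}.
\end{equation}
The same bound holds for the symmetric antidivergence $\mathcal Rf=\nabla a+(\nabla a)^t-(\dv a)I$, where $a=\Delta^{-1}f^\circ$.

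Let $\varrho_0(\theta,s)$ be an even cutoff at scale $1/T$ that vanishes for $d\le2/T$ and equals $1$ for $d\ge3/T$. Let $k,l$ range from $0$ to the degree of $w$. Set $\varrho=\varrho_0\big(1+\sum a_k(s)L_k(\Theta)\big)^{1/2}$, with $a_k$ chosen so that
\begin{equation}\label{rho}
\av{\varrho^2[L_l(\Theta)]}=\delta_{l0};\qquad\text{then}\quad\av{\varrho^2}=1,\quad\av{\varrho^2W}=0 .
\end{equation}
The matrix of this linear system is an invertible diagonal matrix plus $O(1/T)$, so $a_k=O(1/T)$. Let $\cS^\flat$ be the mollification of $\cS$ at scale $1/T$, and put
\begin{equation}\label{C}
\Pi=I-\bt\otimes\bt,\qquad\cC=\varrho^2\big(\Lambda\chi I-\lambda^{-1}\Pi\cS^\flat\Pi\big).
\end{equation}
By \eqref{par}, the second term in $\cC$ is smaller than the first by a factor $O(\epsilon)$.

\subsection{Estimates}

\begin{prop}\label{P2}
There is a relaxed flow $(v_2,p_2,R_2,\kappa_2,\varphi_2)$ with source $\sigma+D_vb$, regular at scale $(G^{-304},G^{-200})$, such that
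\begin{gather}
R_2=\cC+\OO(G^{-210}),\qquad\kappa_2=\tfrac12\tr\cC+\OO(G^{-312}),\qquad\varphi_2=\OO(G^{-312}),\label{r2}\\
\nabla v_2\preceq\lambda,\qquad D_{v_2}\theta_n,\ \ D_{v_2}s,\ \ v_2-v_1,\ \ D_{v_2}(v_2-v_1)\preceq1 .\label{slow}
\end{gather}
Where $d\ge1/(2T)$, for unit vectors $a$,
\begin{equation}\label{shear}
a\cdot\nabla v_2=\lambda(a\cdot\nabla_\theta\Theta)\,\partial_zw+\OO(G^{116}).
\end{equation}
\end{prop}

\begin{proof}
Take
\[
u=W+\lambda^{-1}[\cU]+u'',\qquad u''=-\nabla\Delta^{-1}\big(\lambda^{-1}\dv_x[\cU]\big).
\]
By \eqref{perp} and \eqref{cons} with $f=1$, we have $\dv u\approx0$. By \eqref{com} and \eqref{harm}, $u''\preceq G^{-312}$. It follows that
\[
\nabla(v_1+u)=\lambda\nabla_\theta W+\OO(\omega/h).
\]
This gives \eqref{shear}, since $\lambda hT=G^{116}$. By \eqref{perp}, $u\cdot\nabla\theta_n\preceq1$. This gives \eqref{slow}, and the regularity follows from (G2).

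\emph{The momentum equation.} In $D_{v_1}u+u\cdot\nabla v_1+u\cdot\nabla u$, the main terms are
\[
D_{v_1}W+W\cdot\nabla v_1+\dv_x(W\otimes W)+\dv_\theta([\cU]\otimes W).
\]
The others are harmless. Indeed, derivatives of $\lambda^{-1}[\cU]$ along the flow are $\OO(\omega/(\lambda h))$, and the largest term with $u''$ is $u''\cdot\nabla W\preceq G^{-112}$. By \eqref{com},
\[
\dv_x\big(W\otimes W-[w\otimes w]\big)\preceq h\omega,\qquad\mathcal K:=[\cU]\otimes W-[\cU\otimes w]\preceq h\omega .
\]
So \eqref{cons} with $f=w$ shows that the main terms equal $[F]+\dv Q+\dv_\theta\mathcal K$, up to a harmless term. Note that $\dv_\theta\mathcal K^t=0$ by \eqref{perp}. Hence Corollary \ref{step} applies with $\kappa^\circ=\frac12(\tr\cC)^\circ$ and
\[
q=-\lambda^{-1}[\pi]-\Lambda\chi(\varrho^2-1),\qquad
S=-\lambda^{-1}\big([\cS]+\mathcal K+\mathcal K^t\big)+\Lambda\chi(\varrho^2-1)I-\mathcal Rf .
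\]
Here $f$ is harmless. It collects the errors above and the $x$ derivatives of $\lambda^{-1}[\cS]$, $\lambda^{-1}[\pi]$ and $\lambda^{-1}\mathcal K$, which are $\OO(\lambda^{-1}h^{-1/2})$.

\emph{The means.} The profiles $W,\varrho,\Pi$ are even, while $[\cU],[\cS],\cS^\flat,[\pi],\mathcal K$ are odd. So every mean that is linear in the odd profiles vanishes. Terms that are quadratic in them are $\OO(\lambda^{-2})$. The terms $\Lambda\chi\av{(\varrho^2-1)W}$ vanish by \eqref{rho}. With \eqref{mom} and Proposition \ref{P1}, we obtain $\av{\varphi_2}\preceq G^{-312}$, the formula for $\kappa_2$, and
\[
R_2=\Lambda\chi\varrho^2I-\lambda^{-1}[\cS]+\OO\big(h\omega/\lambda+G^{-312}\big).
\]
Since $\cS$ is $C^{1/2}$ and vanishes on $\mathcal Z$, and $\cS\bt\approx0$, we have
\[
[\cS]-\varrho^2\Pi\cS^\flat\Pi\preceq T^{-1/2}=G^{-10}.
\]
This gives the formula for $R_2$ in \eqref{r2}.

\emph{The oscillating current.} We have $D_{v_2}\kappa_2\preceq T/\lambda$, which is harmless. Multiples of $I$ do no work, so
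\[
R_2:\nabla v_2=-[\cS]:[\partial_zw\otimes\nabla_\theta\Theta]+\text{harmless terms}.
\]
For $|s-n|\le1/15$ the first term is negligible, because $\bt$ does not depend on the variables of mollification and $\cS\bt\approx0$. Elsewhere $\cS$ is Lipschitz, and the term is $\OO(h\omega)$ by \eqref{com} and $\cS\bt\approx0$. Now \eqref{harm} gives $\varphi_2^\circ\preceq G^{-312}$.
\end{proof}

\section{The Third Correction: Rolls in the Shear}\label{s3}

This correction is supported in $\{d\ge1/T\}$. Near this set put
\[
\bn=\frac{\nabla_\theta\Theta}{|\nabla_\theta\Theta|},\qquad\bb=\bt\times\bn,\qquad
\varkappa=\mu\lambda|\nabla_\theta\Theta|\sim G^{305},\qquad Y=\mu\Theta .
\]
The frame $\bt,\bn,\bb$ is orthonormal by \eqref{perp}. In this section, the profiles of Section \ref{s2} are regarded as functions of $(t,x)$.

\subsection{The phases}

Let $p_j=2j-1$ for $1\le j\le16$. Let $m$ be a large odd constant, and put $\gamma_j=\sqrt{m^2-p_j^2}$. For $i\ne j$, the integer
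\[
\gamma_i^2\gamma_j^2=\big(m^2-\tfrac12(p_i^2+p_j^2)\big)^2-\tfrac14(p_i^2-p_j^2)^2
\]
lies strictly between consecutive squares. So the $\gamma_j^2$ have distinct squarefree parts, and the $\gamma_j$ are linearly independent over $\mathbb Q$. By Liouville's inequality,
\begin{equation}\label{dio}
\Big|\sum n_j\gamma_j\Big|\ge c|n|^{-C}\qquad\text{for }n\in\Z^{16}\setminus\{0\}.
\end{equation}

For $t_0\in G^{-180}\Z$ and $|t-t_0|\le2G^{-180}$, let $\Phi$ solve $D_{v_1}\Phi=0$ with $\Phi(t_0,x)=x$. Put
\[
\tilde x=\Phi-(t-t_0)(v_2-v_1).
\]
By \eqref{slow}, $\nabla\tilde x\preceq T$ and $D_{v_2}\tilde x\preceq G^{-180}$. Take a quadratic partition of unity in $t$ at scale $G^{-180}$, and for each $t_0$ one in $\tilde x$ at scale $G^{-240}$. Grouping the products by parity gives sixteen functions $\iota_j$ with $\sum\iota_j^2=1$. Each is a sum of cutoffs with disjoint supports, which we call patches. They satisfy
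\begin{equation}\label{patch}
\nabla\iota_j\preceq G^{260},\qquad D_{v_2}\iota_j\preceq G^{180}.
\end{equation}

Follow the trajectories of $v_2$ back to time $t_0$. By \eqref{slow} and the bound on $D_{v_2}\tilde x$, the variables $\theta,s$ and the coefficients from Section \ref{s1} vary by $\OO(G^{-40})$ on a patch, and on its double. So $\partial_zw$ varies by $\OO(G^{-40})$. On patches that meet $\{d\ge1/T\}$, the frame and $\log\varkappa$ vary by $\OO(1/T)$. On such a patch in group $j$, put
\[
X_j=\gamma_j\varkappa_0\,\bb_0\cdot\tilde x,
\]
where $\varkappa_0,\bb_0$ are the values at one point of the patch. Since $\bb_0\cdot\partial_zw\preceq G^{-40}$, \eqref{shear} gives $(t-t_0)\nabla(\bb_0\cdot v_2)\preceq1/T$. Therefore
\begin{equation}\label{ph}
\nabla Y=\varkappa\big(\bn+\OO(1/T)\big),\qquad\nabla X_j=\varkappa\big(\gamma_j\bb+\OO(1/T)\big),\qquad D_{v_2}Y,\ D_{v_2}X_j\preceq G^{125}.
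\end{equation}

The angles are $Y$, with period $8\pi$, and the $X_j$, with period $2\pi$. Put $\nabla_*=\bn\,\partial_Y+\bb\sum\gamma_j\partial_{X_j}$. By \eqref{dio}, $\nabla_*\cdot\nabla_*$ is invertible on Gevrey functions of mean zero. On profiles we have $\nabla=\varkappa(\nabla_*+\OO(1/G))$. So $\Delta^{-1}$ exists, and $\nabla\Delta^{-1}$ gains $\OO(G^{-305})$.

\subsection{The rolls}

Put
\[
\psi=a_0\sin mY+\sum_{j,\pm}\iota_j\,a_{j\pm}\sin(p_jY\pm X_j),\qquad\bu=m^{-1}\,\bt\times\nabla_*\psi .
\]
Since $\nabla_*\cdot\nabla_*\psi=-m^2\psi$, we have $\bu\cdot\nabla_*\bu=\frac12\nabla_*(|\bu|^2+\psi^2)$.

Let $\mathbf f_{j\pm}=(p_j\bb\mp\gamma_j\bn)/m$. For each $j$, the three tensors $\bb\otimes\bb$ and $\mathbf f_{j\pm}\otimes\mathbf f_{j\pm}$ form a basis of the symmetric tensors on $\bt^\perp$. In this basis $\Pi$ has the coefficients $1-p_j^2/\gamma_j^2$ and $m^2/(2\gamma_j^2)$. Let $c_{j0},c_{j\pm}$ be the coefficients of
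\[
\Pi-(\lambda\Lambda\chi)^{-1}\Pi\cS^\flat\Pi=\Pi+O(\epsilon),
\]
and take $a_0=(2\sum\iota_j^2c_{j0})^{1/2}$ and $a_{j\pm}=(2c_{j\pm})^{1/2}$. With $\mathsf a=\varrho\sqrt{\Lambda\chi}\preceq G^{-100}$, this gives
\begin{equation}\label{cov}
\mathsf a^2\big(\av{\bu\otimes\bu}+\bt\otimes\bt\big)=\cC .
\end{equation}

Next we construct a first integral of $\bu$ that stays at bounded distance from $Y$. Since $a_{j+}-a_{j-}=O(\epsilon)$, we have
\[
\psi=a_0\sin mY+2\sum\iota_ja_{j+}\sin(p_jY)\cos X_j+O(\epsilon).
\]
So $\pm(-1)^k\psi\ge1/2$ at $Y=k\pi\pm\pi/(2m)$, if $m$ is large. Let $\mathsf f$ be an odd Gevrey function equal to $\pi/2$ on $[1/4,\infty)$. Define
\[
\Xi=k\pi+\mathsf f\big((-1)^k\psi\big)\qquad\text{for }|Y-k\pi|\le\pi/(2m),
\]
and let $\Xi=k\pi+\pi/2$ between this strip and the next. Then $\Xi$ is smooth, $\zeta=\Xi-Y$ is periodic, and
\begin{equation}\label{first}
\bu\cdot\nabla_*\Xi=\bu\cdot(\bn+\nabla_*\zeta)=0 .
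\end{equation}
Let $\tilde\varrho$ be a cutoff at scale $1/T$, supported in $\{d\ge1/T\}$ and equal to $1$ on $\supp\varrho$. The main part of the correction is
\[
u_0=\mathsf a\,\bu+\sqrt2\,\mathsf a\sin(\Xi/4)\,\bt+\mu^{-1}\tilde\varrho\,\zeta\,\partial_zw,\qquad
q=-\tfrac12\mathsf a^2\big(|\bu|^2+\psi^2\big)^\circ .
\]
We have $\nabla_*\cdot u_0=0$. By \eqref{first} and $\bt\cdot\nabla_*=0$,
\begin{equation}\label{cancel}
\varkappa\,(u_0\cdot\nabla_*u_0+\nabla_*q)+\lambda(u_0\cdot\nabla_\theta\Theta)\,\partial_zw=0 .
\end{equation}
By \eqref{shear}, the last term is the leading part of $u_0\cdot\nabla v_2$. Thus the shear cancels.

The means are computed from two symmetries. Reversing all angles changes the signs of $\psi,\Xi,\zeta$ and fixes $\bu$. The shift $Y\mapsto Y+\pi$ changes the signs of $\psi,\bu$, fixes $\zeta$, and adds $\pi$ to $\Xi$. Hence $\av{u_0}=0$ and $\av{\zeta\bu}=0$. The shift by $2\pi$ reverses $\cos(\Xi/2)=1-2\sin^2(\Xi/4)$, and the shift by $4\pi$ reverses $\sin(\Xi/4)$. With \eqref{cov}, we get
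\begin{equation}\label{m3}
\av{u_0\otimes u_0}=\cC+\OO(\mu^{-2}),\qquad\big\langle(\tfrac12|u_0|^2+q)u_0\big\rangle=0 .
\end{equation}
In the second identity, the $\bt$ component vanishes by the reversal, and each term of the other components vanishes by one of the three shifts.

\subsection{Proof of the Main Lemma}

The amplitudes in $u_0$ and $q$, divided by their sizes, satisfy \eqref{patch}. So \eqref{ph} gives $\dv u_0\preceq G^{205}/T$. Put
\[
u=u_0-\nabla\Delta^{-1}\dv u_0=u_0+\OO(G^{-120}).
\]
Then $D_{v_2}u\preceq G^{80}$, by \eqref{patch} and \eqref{ph} for $u_0$, and by regularity for $u-u_0$. The errors in replacing $u$ by $u_0$, and $\nabla$ by $\varkappa\nabla_*$, have relative size $\OO(1/T)$. So \eqref{shear} and \eqref{cancel} give
\[
f:=D_{v_2}u+u\cdot\nabla v_2+u\cdot\nabla u+\nabla q\preceq G^{-200}G^{305}/T=G^{85}.
\]
Apply Corollary \ref{step} with $S=-\mathcal Rf\preceq G^{-220}$ and $\kappa^\circ=0$. By \eqref{r2} and \eqref{m3}, the new flow satisfies
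\[
\nabla v_3\preceq G^{205},\qquad R_3,\ \kappa_3\preceq G^{-210},\qquad\av{\varphi_3}\preceq G^{-312}.
\]
Moreover $D_{v_3}\kappa_3+R_3:\nabla v_3\preceq G^{-5}$, so $\varphi_3\preceq G^{-310}$. The phases and the rescaled frame coordinates have gradients $\OO(G^{305})$, and their derivatives along $v_3$ are $\OO(G^{205})$. So (G2) gives regularity at scale $(G^{-305},G^{-205})$.

Levels below $(\delta^3,\delta)$ require the bounds $G^{206}$, $G^{-206}$ and $G^{-309}$ for $\nabla v_3$, $(R_3,\kappa_3)$ and $\varphi_3$, at scale $(G^{-309},G^{-206})$. In every case we have at least a factor $G$ to spare. By (G1), the levels hold once $N$, $M$ and $P$ are large and $\eta$ is small. The bounds \eqref{inc} hold with $C_0$ a power of $G$.

Apart from the transport of phases over times shorter than $1$, every operation was local in $(t,x)$. This gives the local version of the lemma. \qed

\section{Prescribing the Energy Profile}\label{sEn}

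\begin{proof}[Proof of Theorem \ref{T1}, part 1]
This is the argument of \cite{CET,I1}. Let $H=\|v\|_{L^\infty_tC^\alpha_x}$, so that $e\le CH^2$. Let $e_\ell$ be the energy of the spatial mollification of $v$ at scale $\ell\le1$. The commutator estimate gives
\[
|e-e_\ell|\le CH^2\ell^{2\alpha},\qquad|e_\ell'|\le CH^3\ell^{3\alpha-1}.
\]
If $H|t-t'|\le1$, choose $\ell^{1-\alpha}=H|t-t'|$. Otherwise use the bound on $e$. In both cases $|e(t)-e(t')|\le CH^{2/(1-\alpha)}|t-t'|^\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}, part 2]
Suppose first that $e\not\equiv0$ has compact support. We choose a large $L$, then a small $\ell_0$, then a large $C_1$, all depending only on $\alpha$. Put
\[
U_q=C_1\mathcal N(e)\,\delta^q,\qquad\ell_q=\ell_0\,\delta^{q/\alpha},\qquad\tau_q=\ell_q/U_q .
\]
Since $\alpha\le1/3$, we have $\ell_{q+1}\le\delta^3\ell_q$. Since $\gamma(1/\alpha-1)=2$,
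\begin{equation}\label{small}
[e]_{C^\gamma}\,\tau_q^\gamma=o(1)\,U_q^2\qquad\text{as }C_1\to\infty,\text{ uniformly in }q\text{ and }e .
\end{equation}

Let $r_0=1/2$ and $r_{q+1}=r_q+(L+1)\ell_q$, with $\ell_0$ so small that $\sup r_q<1$. Let $g_q(x)$ be a cutoff that equals $1$ for $|x|\le r_q$ and vanishes for $|x|\ge r_q+L\ell_q$. Put
\[
m_q=\int g_q,\qquad c_q=\tfrac32A_0\sum_{j\ge q}m_jU_j^2 .
\]
Let $\mathcal E_q$ be the mollification of $(e/2-c_q)_+$ at scale $L\tau_{q-1}$, with a nonnegative kernel. Define
\[
b_q=(\mathcal E_{q+1}-\mathcal E_q)\,g_q/m_q .
\]
For large $C_1$ we have $\mathcal E_0=0$. By \eqref{small}, $\mathcal E_q=(e/2-c_q)_++o(U_q^2)$, and $e/2\ge c_q-o(U_q^2)$ on $\supp\mathcal E_q$. Therefore
\[
\mathcal E_{q+1}-\mathcal E_q\le\big(\tfrac32A_0+o(1)\big)m_qU_q^2,
\]
with equality on $\supp\mathcal E_q$. Off that set the difference equals $\mathcal E_{q+1}\ge0$. It follows that
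\[
0\le b_q\le2A_0U_q^2,\qquad b_q\ge A_0U_q^2\ \text{ on }\bigcup_{j<q}\supp b_j,\qquad\supp b_q\subseteq\supp e\times B .
\]

Starting from zero, we construct relaxed flows $(v_q,p_q,R_q,\kappa_q,\varphi_q)$ with levels below $(\ell_q,U_q)$. The $q$th flow is supported in $\bigcup_{j<q}\supp b_j$ and has source $\sigma_q=\sum_{j<q}\partial_tb_j$.

We check the hypotheses of the Main Lemma with $b=b_q$. Condition \eqref{b1} was just verified. A trajectory of $v_q$ is either at rest or stays at distance at least $\ell_q$ from $\{g_q\ne1\}$. So $D_{v_q}b_q=\partial_tb_q$, and by \eqref{small},
\[
\ell_q\|\nabla b_q\|+\tau_q\|\partial_tb_q\|\le\big(CA_0/L+o(1)\big)U_q^2 .
\]
For $j\le q$ we have $|\mathcal E_j'|\le C[e]_{C^\gamma}\tau_q^{\gamma-1}$, because $\gamma\le1$. At each $x$ the sequence $g_j/m_j$ has bounded variation, because $g_j$ and $m_j$ are monotone. Summation by parts gives
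\[
|\sigma_q|=\Big|\sum_{j<q}(\mathcal E_{j+1}'-\mathcal E_j')\,g_j/m_j\Big|\le C[e]_{C^\gamma}\tau_q^{\gamma-1}=o(1)\,U_q^2/\tau_q .
\]
Note that no factor $q$ appears, even when $\gamma=1$. So \eqref{b2} holds, and the induction continues.

By \eqref{inc}, $(v_q,p_q)$ converges uniformly. Since $R_q\to0$, the limit solves \eqref{E}. Integrating \eqref{bal} gives $\int(\frac12|v_q|^2+\kappa_q)\,dx=\mathcal E_q$, so the limit has profile $e$. By \eqref{inc} and the momentum equation,
\[
|v-v_q|\le CU_q,\qquad|\nabla v_q|\le U_q/\ell_q,\qquad|\partial_tv_q|\le CU_0U_q/\ell_q .
\]
We have $U_q=U_0(\ell_q/\ell_0)^\alpha$. Choosing $q$ with $\ell_q$ comparable to a given increment proves both H\"older bounds.

For general $e$, apply this to $e(t)f(t/n)$, where $0\le f\le1$ is a cutoff equal to $1$ near $0$. The bounds are uniform in $n$. Pass to a locally uniform limit of the velocities and a weak-$*$ limit of the pressures.
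\end{proof}

\section{Perturbations of Smooth Euler Flows}\label{sPert}

\begin{proof}[Proof of Theorem \ref{T2}]
We first make the background Gevrey inside $\Omega$. On a large ball, write $\bar v=\curl\curl a=\dv\mathcal Ma$, where $\mathcal Ma=2(\dv a)I-\nabla a-(\nabla a)^t$. The symmetric tensor $\bar v\otimes\bar v+\bar pI+\partial_t\mathcal Ma$ is divergence free. By Beltrami's representation it equals $\inc\Gamma$ for a smooth $\Gamma$.

Let $d$ be the distance to the complement of $\Omega$, and let $\rho>0$ be small. Using a Whitney partition of unity, mollify $a,\Gamma,\bar p$ inside $\Omega$ at scale $\rho d$, with a kernel that has many vanishing moments. Call the results $\tilde a,\tilde\Gamma,p_0$, and set
\[
v_0=\curl\curl\tilde a,\qquad R_0=\inc\tilde\Gamma-\partial_t\mathcal M\tilde a-v_0\otimes v_0-p_0I,\qquad\kappa_0=0,\qquad\varphi_0=0 .
\]
In $\Omega$ this is a relaxed flow with source $\sigma_0=R_0:\nabla v_0$. Fix $k\ge6$ with $2^{-k/2}\le\delta^2$. With enough vanishing moments, $v_0-\bar v$, $p_0-\bar p$ and $R_0$ are $O((\rho d)^k)$ together with their first two derivatives. So the flow extends by $(\bar v,\bar p,0,0,0)$ outside $\Omega$. By the interpolation in (G1), the Gevrey norms at scale $c\rho d$ are $O((\rho d)^{k/2})$ for $R_0$, and $O((\rho d)^{-1/2})$ for $v_0$ and $\nabla v_0$.

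Fix a small $H>0$, and fix $d_0$ with $K\subset\{d>2d_0\}$. Put
\[
d_q=2^{-q}d_0,\qquad\Omega_q=\{d>d_q\},\qquad U_q=H\rho\,\delta^q,\qquad\ell_q=\rho^3\delta^{3q}.
\]
As $\rho\to0$ we have $\tau_q=\ell_q/U_q=o((\rho d_q)^{3/2})$, uniformly in $q$. So for small $\rho$ and every $q$, the initial flow has levels below $(\ell_q,U_q)$ on $\Omega_{q+3}\setminus\Omega_q$. For $q=0$ this holds on all of $\Omega_3$. Also $|R_0|\le\eta U_q^2$ outside $\Omega_q$.

Let $b_q=A_0U_q^2g_q$, where $g_q(t,x)$ is a cutoff at scale $d_q$ that equals $1$ on $\Omega_q$ and is supported in $\{d>3d_q/4\}$. We claim by induction that the $q$th flow has levels below $(\ell_q,U_q)$ on $\Omega_{q+3}$ and equals the initial flow on $\{d\le3d_q/2\}$.

Given this at stage $q$, condition \eqref{b1} holds. The derivatives of $g_q$ are supported where the flow is the initial one, so
\[
\ell_q\|\nabla b_q\|+\tau_q\|D_{v_q}b_q\|=o(U_q^2).
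\]
The source satisfies $|\sigma_q|\le C\rho^k+C\sum_jU_j^2/d_j=O(\rho^2)$, whereas $U_q^2/\tau_q=H^3$. So \eqref{b2} holds for small $\rho$. Apply the local Main Lemma with $E=\Omega_{q+2}$, noting that $E^+\subset\Omega_{q+3}$. On $\Omega_{q+4}\setminus\Omega_{q+2}$ the bounds for the initial flow apply. This completes the induction.

The limit solves \eqref{E} and equals $(\bar v,\bar p)$ outside $\Omega$. As in Section \ref{sEn}, we have $|v-v_q|\le CU_q$ and $|\nabla_{t,x}v_q|\le CU_q/\ell_q$ in $\Omega$, with $C$ independent of $H$ once $\rho$ is small. Hence
\[
\|v-\bar v\|_{C^{1/3}_{t,x}}\le CH+O(\rho^k),
\]
which is less than $\varepsilon$ if $H$ and $\rho$ are small. Finally, integrating \eqref{bal} gives
\[
\frac12\int\big(|v|^2-|\bar v|^2\big)(t,x)\,dx=\sum_q\int b_q(t,x)\,dx+O(\rho^k).
\]
If the slice at time $t$ meets $K$, the term $q=0$ is at least $cH^2\rho^2d_0^3$. The other terms are nonnegative, so the right side is positive for small $\rho$.
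\end{proof}

\end{document}
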